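\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\ensuremath{\mathbb{H}}}
\newcommand{\CC}{\ensuremath{\mathcal{C}}}
\newcommand{\lk}{{\mathrm{lk}}}
\newcommand{\st}{{\mathrm{st}}}
\newcommand{\vol}{{\mathrm{vol}}}

\begin{document}

\title[On Heawood's square root law]{On Heawood's square root law for triangulated manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of vertices needed to triangulate a closed surface grows like the square root of its genus. We extend
this law to higher dimensions: (a) a connected closed combinatorial $d$-manifold with $N$ vertices of bounded degree
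is PL homeomorphic to one with $O(\sqrt N)$ vertices; (b) for every connected closed $3$-manifold other than $S^3$, the
minimal number of vertices is, up to absolute constant factors, the square root of Walkup's invariant, and also the
square root of the minimal number of tetrahedra; (c) for closed hyperbolic $d$-manifolds with injectivity radius
bounded below, it is of the order of the square root of the volume.
\end{abstract}

\maketitle

\noindent {\small {\em MSC 2020\,:} 57Q15, 57K30, 05E45.

\noindent {\em Keywords:} Vertex-minimal triangulations; Heawood's inequality; Stacked balls; Hyperbolic manifolds.}

\section{Introduction}

How many vertices are needed to triangulate a given manifold is one of the oldest questions of combinatorial
topology. For a connected closed manifold $M$, let $n(M)$ be the least number of vertices of a simplicial complex
homeomorphic to $M$. For surfaces, Heawood's inequality $\binom{n(M)-3}{2}\geq 3(2-\chi(M))$ determines $n(M)$ with
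three exceptions, by the work of Ringel \cite{Ri} and of Jungerman and Ringel \cite{JR}. So $n(M)$ grows like the square
root of the genus. The aim of this paper is to prove square root laws of this kind in dimension $d\geq 3$.

For a triangulation $\Delta$ of a closed $d$-manifold with $f_0$ vertices and $f_1$ edges, put
$g_2(\Delta)=f_1-(d+1)f_0+\binom{d+2}{2}$. Since $f_1\leq\binom{f_0}{2}$, we have
\begin{align}\label{heawood}
\binom{f_0-d-1}{2}\geq g_2(\Delta).
\end{align}
Novik and Swartz \cite{NS} proved that $g_2(\Delta)\geq\binom{d+2}{2}\beta_1(\Delta;\mathbb Z/2\mathbb Z)$, and this turns
\eqref{heawood} into an analogue of Heawood's inequality \cite{LSS}. The triangulations which attain it are called
tight-neighborly. By results of Kalai, of Bagchi, and of Datta and Murai, they arise from stacked spheres by handle
additions (see \cite{DM}), and in dimension $3$ they are exactly the tight triangulations \cite{BDS}. Thus the
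equality case concerns only spheres and connected sums of sphere bundles over the circle.

For an arbitrary $3$-manifold $M$, the role of the genus is played by Walkup's invariant $\Gamma(M)$, the minimum of
$g_2$ over all triangulations of $M$ \cite{Wa,LSS}. By \eqref{heawood} we have $n(M)\geq\sqrt{2\Gamma(M)}$. Very
economical triangulations have been found for special families, see for instance \cite{BDSS,Sp}. For general $M$,
however, the best upper bound known to us is linear in $\Gamma(M)$, and comes from Walkup's work. Walkup also showed
that every $3$-manifold has a neighborly triangulation, but his construction increases the number of vertices.

Our main result says that any triangulation of bounded degree can be compressed quadratically. In every dimension
$d\geq3$, a connected closed combinatorial manifold with $N$ vertices of bounded degree is PL homeomorphic to one with
$O(\sqrt N)$ vertices (Theorem \ref{theo:main}). No assumption is made on the topology, and the exponent $1/2$ is
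optimal in every dimension.

In dimension $3$ the bound on the degrees can be dropped, and we obtain the order of magnitude of $n(M)$ for all
$3$-manifolds. Up to absolute constant factors it is $\sqrt{\Gamma(M)}$ for $M\neq S^3$, and it is also the square root of
the least number of tetrahedra from which $M$ can be glued (Theorem \ref{theo:three}). For example, $n(L(p,1))$ is of
order $\sqrt p$, and the number of $3$-manifolds which can be triangulated with at most $n$ vertices is
$n^{\Theta(n^2)}$ (Corollaries \ref{cor:lens} and \ref{cor:count}). For hyperbolic manifolds of any fixed dimension
with injectivity radius bounded below, we show that $n(M)$ is of order $\sqrt{\vol(M)}$ (Theorem \ref{theo:hyp}). All
these results concern orders of magnitude. We do not determine the optimal constants.

The proof works by identifying vertices. A graph of bounded degree on $N$ vertices has a proper coloring with
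$O(\sqrt N)$ colors in which no two edges get the same pair of colors \cite{ML}. Newman \cite{Ne} identified the color
classes of similar colorings to get small complexes with prescribed torsion. Such identifications change the
topology, and so do handle additions. We instead bring two vertices to opposite sides of a common $(d-1)$-face
before we identify them. We do this inside stacked balls which pass through all the vertices, a tool which goes
back to Walkup \cite{Wa} and Swartz \cite{Sw}. The vertices are arranged in rows, and consecutive rows are folded onto
each other. Each row is first shifted at random, like the packets in the scheduling method of Leighton, Maggs and Rao
\cite{LMR}. This disposes of a fixed fraction of the vertices, and we repeat the procedure on the rest.

Section 2 contains the local moves which we use. Section 3 develops a way to subdivide stacked balls. The main
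theorem is proved in Section 4, and it is applied to $3$-manifolds and to hyperbolic manifolds in Section 5.

\section{Preliminaries}

We consider only finite simplicial complexes, and write $f_i(\Delta)$ for the number of $i$-faces of $\Delta$. The link
and the closed star of a vertex $v$ are denoted by $\lk(v)$ and $\st(v)$, the join by $\ast$, and the complex of all
subsets of a set $\sigma$ by $\overline\sigma$. The {\em degree} of a vertex is the number of its neighbors in the graph
of $\Delta$. Balls and spheres are combinatorial, that is, PL homeomorphic to a simplex or to its boundary. We refer
to \cite{RS} for PL topology.

Up to the end of Section 4 we fix $d\geq3$, and a {\em manifold} is a connected simplicial complex in which every
vertex link is a $(d-1)$-sphere. Two manifolds are {\em equivalent} if they are PL homeomorphic. The $d$-faces are
called {\em facets} and the $(d-1)$-faces {\em ridges}. A ridge $\rho$ lies in exactly two facets $\rho\cup\{u\}$ and
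$\rho\cup\{v\}$, and we call $u$ and $v$ its {\em apexes}. The {\em dual graph} has the facets as nodes and the ridges
as edges.

Let $B$ be a $d$-ball in a manifold $\Delta$, and let $B'$ be a $d$-ball with $\partial B'=\partial B$, none of whose
interior faces belongs to $\Delta$. Replacing $B$ by $B'$ gives an equivalent manifold. If $B'=c\ast\partial B$ for a new
vertex $c$, we say that we {\em cone} $B$ from $c$. If the apexes $u,v$ of a ridge $\rho$ are not adjacent, we can
replace the two facets containing $\rho$ by $\overline{\{u,v\}}\ast\partial\overline\rho$. This is the {\em flip} at
$\rho$. Its only effect on the graph is to add the edge $uv$. The following familiar move reduces the number of
vertices. We call it the {\em fold} at $\rho$.

\begin{lemma}\label{lemma:fold}
Let $\rho$ be a ridge of a manifold $\Delta$ whose apexes $u,v$ are not adjacent and have no common neighbor outside
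$\rho$. Delete $\rho$ and the two facets containing it, and identify $u$ with $v$. The result is a manifold equivalent
to $\Delta$.
\end{lemma}

\begin{proof}
By assumption $\st(u)\cap\st(v)=\overline\rho$. Hence $\st(u)\cup\st(v)$ is a $d$-ball, with boundary
$(\lk(u)\cup\lk(v))\setminus\{\rho\}$. The operation amounts to coning this ball.
\end{proof}

We also need a path of facets which visits all the vertices.

\begin{lemma}\label{lemma:path}
Let $\Delta'$ be obtained from a manifold $\Delta$ by coning each facet $\sigma$ from a new vertex $c_\sigma$. Then the
dual graph of $\Delta'$ contains a path such that each vertex of $\Delta'$ lies in a ridge crossed by this path.
\end{lemma}

\begin{proof}
An edge cut in the dual graph of $\Delta$ is a non-zero $(d-1)$-cycle modulo $2$, so it consists of at least $d+1\geq4$
ridges. Every $4$-edge-connected graph has a closed walk which visits all nodes and repeats no edge \cite{Ja}. Take
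such a walk in the dual graph of $\Delta$. Whenever it enters $\sigma$ through $\rho$ and leaves through $\rho'$, replace
this visit by the two facets $\rho\cup\{c_\sigma\}$ and $\rho'\cup\{c_\sigma\}$. No facet occurs twice, so we get a cycle
in the dual graph of $\Delta'$. At this visit it crosses the ridges $\rho$, $(\rho\cap\rho')\cup\{c_\sigma\}$ and $\rho'$,
whose union is $\sigma\cup\{c_\sigma\}$. Now break the cycle at a ridge $\rho_0$ of $\Delta$. The resulting path has the
required property, since each vertex of $\Delta$ lies in a facet of $\Delta$ which does not contain $\rho_0$.
\end{proof}

\section{Tracks and chains}

When we walk along a path of facets, the vertices of the current ridge are exchanged one at a time. In this section
we record these exchanges on a time axis, and use this description to subdivide the path.

\begin{definition}\label{def:chain}
A {\em track} is a subdivision of $[0,1]$ into finitely many closed intervals, each carrying a {\em label}. The
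subdivision points are its {\em switches}. A {\em chain} in a manifold $\Delta$ is a family $\CC$ of $d$ tracks, labelled
by vertices of $\Delta$, such that
\begin{enumerate}[{\rm (a)}]
\item there is at least one switch, and no two tracks have a common switch;
\item for each switch $t$, the labels of the $d+1$ intervals containing $t$ form a facet $\sigma_t$ of $\Delta$, and
different switches give different facets.
\end{enumerate}
These are the {\em facets of $\CC$}. A chain is {\em simple} if all its labels are distinct. Two chains are {\em
disjoint} if they have no facet in common.
\end{definition}

If $t$ is not a switch, the labels at time $t$ form a ridge, which we also denote by $\sigma_t$. Every path in the dual
graph is the sequence of facets of some chain: at each facet, the entering vertex takes over the track of the leaving
vertex. Any run of consecutive facets of a simple chain forms a stacked $d$-ball. Its interior faces are its facets
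and the ridges between consecutive facets. We regard a track with distinct labels also as a path on its labels.

\begin{lemma}\label{lemma:insert}
Let $\CC$ be a chain in a manifold $\Delta$. Let $T$ be a track whose labels are distinct new vertices, which has at
least one switch and no switch in common with $\CC$. Assume that $\CC$ is simple, or that no interval of $T$ contains
two switches of $\CC$. Then $\Delta$ is equivalent to a manifold $\Delta'$ with the following properties.
\begin{enumerate}[{\rm (i)}]
\item The graph of $\Delta'$ is obtained from that of $\Delta$ by adding the path $T$ and joining each label of $T$ to
the labels of all intervals of $\CC$ which meet its interval.
\item All facets of $\Delta$ which are not facets of $\CC$ belong to $\Delta'$. The number of new facets is at most $d+1$
times the total number of switches of $\CC$ and $T$.
\item Replacing any one track of $\CC$ by $T$ gives a chain in $\Delta'$, and these $d$ chains are pairwise disjoint.
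\end{enumerate}
\end{lemma}

\begin{proof}
Call a label of $T$ {\em busy} if its interval contains a switch of $\CC$. For each busy label $c$, the facets
$\sigma_t$ with $t$ in its interval form a ball, which we cone from $c$. Let $c,c'$ be busy labels with no busy label
between them. They are now the apexes of the ridge $\rho$ between their two balls. Flip at $\rho$, and subdivide the
new edge $cc'$, whose link is $\partial\overline\rho$, by the labels of $T$ between $c$ and $c'$. If the first busy label
$c$ has a predecessor, cone the facet $\sigma_0\cup\{c\}$ from it, and continue in this way back to the first label of $T$.
Do the same at the other end.

The new facets are of three kinds:
\begin{itemize}
\item $(\sigma_t\setminus\{a\})\cup\{c\}$, where $t$ is a switch of $\CC$ in the interval of $c$, and $a$ is the label
at time $t$ of a track of $\CC$ which does not switch at $t$;
\item $(\sigma_t\setminus\{a\})\cup\{c,c'\}$, where $T$ switches from $c$ to $c'$ at time $t$, and $a\in\sigma_t$;
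\item $\sigma_0$ with the first label of $T$, and $\sigma_1$ with the last label of $T$.
\end{itemize}
Only facets and ridges of $\Delta$ were removed, and ridges are not edges because $d\geq3$. This gives (i) and (ii).
The chain in which $T$ replaces a track $A$ consists of those facets of the first two kinds in which $a$ is taken from
$A$. This gives (iii).
\end{proof}

We say that $\Delta'$ is obtained by {\em inserting} $T$ into $\CC$. By (ii), chains disjoint from $\CC$ are not affected.
The next variant lets the new track pass through old vertices.

\begin{lemma}\label{lemma:keep}
In the situation of Lemma $\ref{lemma:insert}$, fix a track $A$ of $\CC$. Choose some intervals of $T$, each of which
contains no switch of $\CC$ and lies between two intervals of $T$ that do. Relabel each chosen interval by the label
of $A$ at that time, and call the resulting track $T'$. Then $\Delta$ is equivalent to a manifold which satisfies
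{\rm (ii)}, whose graph is the one in {\rm (i)} without the discarded labels, and in which replacing $A$ by $T'$ gives a
chain.
\end{lemma}

\begin{proof}
A chosen interval lies between two busy labels $c,c'$. In the previous proof, omit the flip and the subdivision at
the corresponding ridge $\rho$. The facets $\rho\cup\{c\}$ and $\rho\cup\{c'\}$ remain, and they are the facets of the
new chain at the two ends of the chosen interval.
\end{proof}

We say that the labels of $A$ which occur on $T'$ are {\em kept}.

\begin{lemma}\label{lemma:span}
Let $\Delta$ be a manifold with $N$ vertices, all of degree at most $\delta$. Then $\Delta$ is equivalent to a manifold
$\Delta_1$ with $O(N)$ vertices, all of degree $O(1)$, which contains a simple chain having every vertex as a label. Each
track of this chain has at least three labels. The constants depend only on $d$ and $\delta$.
\end{lemma}

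\begin{proof}
Call the time between two consecutive switches of a chain a {\em gap}. By Lemma \ref{lemma:path}, the manifold
$\Delta'$ has a chain in which each vertex $v$ is the label of some track, say of track number $i(v)$, throughout some
gap. For $i=1,\dots,d$ in turn, we replace track $i$ by means of Lemma \ref{lemma:keep}. The inserted track has one
interval around each switch of the current chain, and one further interval inside each gap. We keep each vertex $v$
of $\Delta'$ with $i(v)=i$ exactly once, and keep nothing else. This is possible because each step puts two new switches
into every gap, so that every old gap contains a new one.

After $d$ steps each vertex, old or new, occurs as a label exactly once. In one step, a new vertex gets at most $d+3$
neighbors, and an old vertex gets at most three new neighbors for each facet of the chain containing it. So the
degrees stay bounded, and the number of vertices grows by a bounded factor.
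\end{proof}

The following special case of Lemma \ref{lemma:keep} will be used repeatedly.

\begin{definition}\label{def:companion}
Let $A$ be a track with distinct labels $a_1,\dots,a_m$, where $m\geq3$, and let $S\subseteq X\subseteq\{2,\dots,m-1\}$.
A {\em companion} of $A$ of type $(X,S)$ is a track with labels
\begin{align}
b_1,\ [x_2],\ b_2,\ [x_3],\ \dots,\ [x_{m-1}],\ b_{m-1}, \nonumber
\end{align}
where $x_i$ is present only for $i\in X$. Here $x_i=a_i$ for $i\in S$, and all the other labels are new vertices. The
interval of $b_i$ contains the switch from $a_i$ to $a_{i+1}$ in its interior. Thus the interval of $x_i$ lies in the
interior of that of $a_i$. If $A$ is a path in a graph $G$, then {\em adding the companion to $G$} means adding this new
path, the edges $b_ia_i$ and $b_ia_{i+1}$, and the edges $x_ia_i$ for $i\in X\setminus S$.
\end{definition}

If the vertices $a_i$ with $i\in S$ are pairwise non-adjacent, the companion is an induced path of the new graph.
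Suppose that $A$ belongs to a simple chain which has no switch in common with the companion, and no switch in the
intervals of the $x_i$ with $i\in S$. Then Lemma \ref{lemma:keep} replaces $A$ by its companion.

\section{Triangulations with few vertices}

In this section $\Delta$ is a manifold with $N$ vertices, all of degree at most $\delta$, and implied constants depend
only on $d$ and $\delta$. Working only with graphs and tracks, we first plan which vertices are to be identified. Then we
carry out the plan in the manifold.

Let $\Delta_1$ and the simple chain $\CC$ be given by Lemma \ref{lemma:span}, and color the graph of $\Delta_1$ properly
with $O(1)$ colors. For each track $A=(a_1,\dots,a_m)$ of $\CC$ and each color, take a companion of type $(S,S)$, where
$S$ is the set of those $i\in\{2,\dots,m-1\}$ for which $a_i$ has this color. We call these companions the {\em primary
tracks}. We choose them so that the interval of a kept label contains no switch of any other primary track. Let $G$ be
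the graph of $\Delta_1$ with all primary tracks added. It has $O(N)$ vertices, and its maximal degree $D$ is $O(1)$.
The primary tracks are $O(1)$ vertex-disjoint induced paths of $G$, and they cover all but $2d$ of its vertices.

We treat the primary tracks one after another. The treatment of a primary track $P$ consists of {\em rounds}
$j=1,2,\dots$. Each round enlarges $G$ and changes a partition of its vertices into {\em classes}. Before the very
first round all classes are singletons. Round $j$ starts with a track $P_j=(p_1,\dots,p_m)$, where $P_1=P$ and $m=m_j$.
It is an induced path of $G$, and its labels are labels of $P$ which form singleton classes. Put
\begin{align}
D_j=D+5j,\qquad \ell=\lceil\sqrt m\,\rceil,\qquad s=2D_j(\ell+D_j),\qquad k=\Big\lfloor\frac{m-2}{4s}\Big\rfloor. \nonumber
\end{align}
If $k=0$, the treatment of $P$ ends. Otherwise the round has four steps.

\smallskip

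(R1) The {\em weight} of a vertex is the number of its neighbors on $P_j$. Every class which is not a singleton was
created, with a linear order, in step (R4) of an earlier round on some primary track. Run through each such class in
this order, and cut it whenever the weight accumulated since the last cut reaches $\ell$. The pieces are the new classes.

\smallskip

(R2) Put $e_y=4sy+1$ for $0\leq y\leq k$. For $1\leq y\leq k$, {\em block} $y$ consists of the $4s$ labels $p_i$ with
$e_{y-1}<i\leq e_y$. The labels in positions $s+2,s+4,\dots,3s$ of a block are its {\em candidates}. Choose
$r_1,\dots,r_k\in\{1,\dots,s\}$. Let $X$ consist of the indices of the $s$ candidates, the first $r_y$ labels and the last
$s-r_y$ labels of block $y$, for all $y$.

In a companion of $P_j$ with this set $X$, exactly $6s-1$ labels lie strictly between $b_{e_{y-1}}$ and $b_{e_y}$. They
form {\em row} $y$. Number them $1,\dots,6s-1$, forwards if $y$ is odd and backwards if $y$ is even. A {\em column}
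consists of the $k$ labels with a given number. By the column of a candidate $p_i$ we mean that of $x_i$. Its number is
$\pm r_y$ plus a constant, where $y$ is the block of $p_i$.

\smallskip

(R3) Call two candidates {\em rivals} if some class contains a neighbor of each of them. A candidate is {\em good} if it
has no rival in its column. We choose $r_1,\dots,r_k$ so that the number of good candidates is as large as possible.
Let $S$ be the set of their indices.

\smallskip

(R4) Add to $G$ a companion $Y$ of $P_j$ of type $(X,S)$. It is an induced path. Each column of $Y$ becomes a class,
ordered by rows, and the other labels of $Y$ become singleton classes. For each $i\in S$, add the edge $p_{i-1}p_{i+1}$
to $G$, remove $p_i$ from $P_j$, and merge its interval into that of $p_{i-1}$. This gives $P_{j+1}$, which is again an
induced path.

\smallskip

For $0\leq y\leq k$, let $\tau_y$ be the switch of $P_j$ in the interval of $b_{e_y}$. We call $\tau_0,\dots,\tau_k$ the
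{\em stations} of the round. The classes obtained after the last round on the last primary track are the {\em final
classes}. Each of them is a singleton, or consists of the labels of one column in some consecutive rows.

\begin{lemma}\label{lemma:count}
In every round, $m_{j+1}\leq\frac{17}{18}m_j$. The rounds $j,j+1,\dots$ on a primary track have $O(\sqrt{m_j})$ stations
altogether. The number of final classes is $O(\sqrt N)$.
\end{lemma}

\begin{proof}
A label of $P$ gains at most five neighbors in a round on $P$, and none in the other rounds. A vertex created in a
round has at most two neighbors on $P$. So at the start of round $j$, the labels of $P_j$ have degree at most $D_j$, and
all weights are at most $D_j$. The total weight is at most $D_jm$. Hence (R1) makes at most $D_j\sqrt m$ cuts, and
afterwards each class has total weight at most $\ell+D_j$.

It follows that a candidate has at most $D_j(\ell+D_j)=s/2$ rivals. Choose the $r_y$ independently and uniformly at
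random. Two candidates of one block never share a column, and two candidates of different blocks do so with
probability at most $1/s$. So each candidate is good with probability at least $1/2$. Therefore the choice made in (R3)
gives $|S|\geq sk/2$. Since $m\leq4s(k+1)+1\leq9sk$, the first statement follows. It implies the second, because a round
has $k+1\leq\sqrt m+1$ stations.

Step (R4) creates $6s-1$ columns and at most $k+4s$ singletons. Together with the cuts, round $j$ thus accounts for
$O(j^2\sqrt{m_j})$ classes, and the sum of these numbers over $j$ is $O(\sqrt N)$. When the treatment of $P$ ends, we
have $m\leq4s+1$ and $j=O(\log N)$, so only $m=O(D_j^2)=O(\log^2N)$ labels are left on $P_j$. As there are $O(1)$
primary tracks, the last statement follows.
\end{proof}

\begin{lemma}\label{lemma:rival}
Let $u$ and $v$ be distinct labels in one column of the companion $Y$ of some round. At the end of this round, no
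class disjoint from $Y$ contains both a neighbor of $u$ and a neighbor of $v$.
\end{lemma}

\begin{proof}
If $u$ and $v$ are both good candidates, this holds because they are not rivals, and their new neighbors lie on $Y$.
Suppose that $u$ is a new vertex. Its neighbors outside $Y$ are labels of $P_j$ which form singleton classes. Since
$P_j$ was an induced path, the neighbors on $P_j$ of any label in row $y$ belong to block $y$. But $u$ and $v$ lie in
different rows.
\end{proof}

\begin{theorem}\label{theo:main}
For all $d\geq3$ and $\delta$ there is a constant $C$ with the following property. Every connected closed combinatorial
$d$-manifold with $N$ vertices, all of degree at most $\delta$, is PL homeomorphic to a combinatorial manifold with at
most $C\sqrt N$ vertices and at most $CN$ facets.
\end{theorem}

\begin{proof}
We may assume that $N$ is so large that the plan above contains at least one round. Starting from $\Delta_1$, we build
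an equivalent manifold whose vertices are the final classes and some further vertices, called {\em hubs}. The hubs are
the labels of auxiliary {\em hub tracks}, which we insert into simple chains. Each hub track has one switch close to
each station in a specified set, and no other switches. Here ``close'' refers to a distance much smaller than all
distances between distinct switches in the plan, and the switches of hub tracks are chosen different from all other
switches.

Let $A$ be a track of a simple chain. By Lemma \ref{lemma:insert}(iii), the insertion of one hub track gives $d-1\geq2$
disjoint simple chains containing $A$. The insertion of $d-1$ hub tracks in turn replaces all tracks other than $A$. So
with $O(1)$ insertions we get any bounded number of disjoint simple chains, each consisting of $A$ and $d-1$ new hub
tracks with prescribed stations. We call these chains {\em copies} of $A$.

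\smallskip

\noindent{\em The initial step.} Here the hub tracks switch close to all stations of all rounds. We put these switches
outside the intervals of the kept labels of the primary tracks. This is possible because every station is a switch of
a primary track, and so is not in the interior of such an interval. Insert one hub track into $\CC$, and assign to
track number $i$ of $\CC$ the resulting chain which omits track number $i+1$ (mod $d$). From it make one copy of track $i$
for each color. In this copy, replace track $i$ by the corresponding primary track, using Lemma \ref{lemma:keep}.

We now go through the rounds in the order of the plan. The following statements hold before the first round, and we
shall see that they hold before every round.
\begin{enumerate}[{\rm (a)}]
\item The graph induced on the vertices other than hubs is obtained from the current graph $G$ as follows. For the
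companion of each completed round, identify its labels according to the final classes, and add some edges between
its labels.
\item The track $P_j$ and the primary tracks not yet treated lie in pairwise disjoint simple chains, whose other tracks
are hub tracks.
\end{enumerate}
Consider round $j$ on $P$. Call a hub track {\em standard} if it switches just after each station of the rounds
$j,j+1,\dots$ on $P$. Make two copies of $P_j$, using standard hub tracks.

\smallskip

\noindent{\em The first copy.} Step (R4) never moves the left endpoint of the interval of a remaining label. So each
station of the rounds $j,j+1,\dots$ is the left endpoint of the interval of a label of $P_j$ which is not a good
candidate of round $j$. Hence standard hub tracks do not switch in the interval of a good candidate $p_i$. Let $H$ be
the set of the $d-1$ hubs of the first copy during this interval. The ridge $H\cup\{p_i\}$ has the apexes $p_{i-1}$ and
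$p_{i+1}$, which are not adjacent by (a). Flip at all these ridges. The first copy becomes a simple chain containing
$P_{j+1}$.

\smallskip

\noindent{\em The second copy.} Here we replace $P_j$ by $Y$, using Lemma \ref{lemma:keep}. All edges added to $G$ in
(R4) are now present. Insert one standard hub track to get two disjoint chains containing $Y$. In the first, replace
the hub tracks by new ones which switch close to the $\tau_y$ with $y$ odd. In the second, do the same with the
$\tau_y$ with $y$ even. We call these $2(d-1)$ hub tracks {\em special}. For $1\leq y<k$, let $H_y$ be the set of the
$d-1$ special hubs at time $\tau_y$ in that chain whose hub tracks do not switch close to $\tau_y$. Then $H_y$ forms a
facet with every edge of the subpath of $Y$ which consists of row $y$, the vertex $b_{e_y}$ and row $y+1$. We claim:
\begin{enumerate}
\item[$(\ast)$] If a hub is adjacent to labels of two different rows of $Y$, then it belongs to some $H_y$, and these
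are the rows $y$ and $y+1$.
\end{enumerate}

Let $v$ be a label in row $y$. By Lemma \ref{lemma:insert}(i), the interval of a hub adjacent to $v$ meets the interval
of $v$ on some track. All intervals of $v$ lie strictly between $\tau_{y-1}$ and $\tau_y$. This is clear for its interval
on $Y$. If $v$ is a good candidate $p_i$, then it also occurs on $P_1,\dots,P_j$, and possibly on a track of $\CC$. Its
interval on $\CC$ is covered by the intervals of $v$ and its two neighbors on $P_1$, and each of the tracks
$P_1,\dots,P_j$ refines the next one. So all these intervals are covered by those of $p_{i-1},p_i,p_{i+1}$ on $P_j$,
none of which is at an end of the block.

A hub adjacent to $v$ was inserted in the initial step, or belongs to a standard track of one of the rounds
$1,\dots,j$ on $P$, or belongs to a special track of the present round. In the first two cases its track switches close
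to each of $\tau_0,\dots,\tau_k$, so it is adjacent to only one row. In the last case $(\ast)$ follows from the definition
of the special tracks. This proves the claim.

\smallskip

\noindent{\em Folding the rows.} For $y=1,\dots,k-1$ in turn, we fold row $y+1$ onto row $y$. Put $L=6s-1$ and $H=H_y$.
List the two rows starting from $b_{e_y}$, as $u_1,\dots,u_L$ for row $y$ and $v_1,\dots,v_L$ for row $y+1$, and put
$u_0=v_0=b_{e_y}$. Then $u_i$ and $v_i$ lie in the same column. The vertex $u_i$ may already have been identified with
labels of this column in earlier rows.

We perform steps $i=1,\dots,L$. Before step $i$, the set $H$ forms a facet with each edge of the path
\begin{align}
u_L,\dots,u_i,u_{i-1},v_{i-1},v_i,\dots,v_L, \nonumber
\end{align}
in which $u_{i-1}$ and $v_{i-1}$ may be a single vertex. If they are distinct, we first flip at $H\cup\{u_{i-1}\}$, which
creates the edge $u_iv_{i-1}$. In both cases the ridge $\rho=H\cup\{v_{i-1}\}$ now has the apexes $u_i$ and $v_i$. We fold
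at $\rho$ if $u_i$ and $v_i$ lie in the same final class, and flip at $\rho$ otherwise. This gives the situation required
before step $i+1$.

We check that these moves are allowed. The path $Y$ was induced, and the foldings of earlier rows did not change the
neighbors of any label after $b_{e_y}$. The steps before step $i$ joined or identified only vertices among
$u_1,\dots,u_{i-1},v_1,\dots,v_{i-1}$. So $u_i$ is not adjacent to $v_i$, and it is not adjacent to $v_{i-1}$ before step
$i$ unless $u_{i-1}=v_{i-1}$. This justifies the flips.

For the fold, let $w$ be a common neighbor of $u_i$ and $v_i$. If $w$ is a hub, then $w\in H$ by $(\ast)$. If $w$ is
neither a hub nor on $Y$, then by (a) the vertices of $G$ which it represents lie in one class at the end of this round,
since later rounds only cut the existing columns further. This contradicts Lemma \ref{lemma:rival}. Finally, the
neighbors of $v_i$ on $Y$ are $v_{i-1}$ and the label following $v_i$, and the latter is not adjacent to $u_i$. Thus
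$w\in\rho$, and Lemma \ref{lemma:fold} applies.

These moves delete only facets containing $H_y$. So the facets needed for the next value of $y$ survive. The chains
containing $P_{j+1}$ and the untreated primary tracks have no label on $Y$ or in $H_y$, so they are unchanged. Hence (a)
and (b) hold after the round.

\smallskip

\noindent{\em The count.} At the end, the vertices are the final classes and the hubs. By Lemma \ref{lemma:count}, there
are $O(\sqrt N)$ final classes, the initial step uses $O(\sqrt N)$ hubs, and round $j$ uses $O(\sqrt{m_j})$ hubs. Since the
$m_j$ decrease geometrically, there are $O(\sqrt N)$ vertices in all. By Lemma \ref{lemma:insert}(ii), and since a round
contains $O(m_j)$ flips, the initial step adds $O(N)$ facets and round $j$ adds $O(m_j)$. So there are $O(N)$ facets.
\end{proof}

Lifting a triangulation to a covering space does not change the degrees, so we get the following.

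\begin{corollary}\label{cor:cover}
For every connected closed PL manifold $M$ of dimension at least $3$ there is a constant $C_M$ such that each connected
$k$-sheeted cover of $M$ has a combinatorial triangulation with at most $C_M\sqrt k$ vertices.
\end{corollary}

\begin{remark}
The exponent in Theorem \ref{theo:main} cannot be lowered in any dimension. The connected sum of $k$ copies of
$S^{d-1}\times S^1$ has a triangulation of bounded degree with $O(k)$ vertices. By \eqref{heawood} and the inequality of
Novik and Swartz, each of its triangulations has at least $\sqrt{(d+1)(d+2)k}$ vertices.
\end{remark}

\section{Three-manifolds and hyperbolic manifolds}

We now turn to two classes of manifolds for which Theorem \ref{theo:main} gives the true order of $n(M)$. All manifolds
in this section are connected and closed. Every triangulation of a $3$-manifold is combinatorial, and its degrees can
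be reduced by means of the following separator theorem \cite{Mi}.

\begin{proposition}[Miller]\label{prop:miller}
Every triangulated $2$-sphere with $q$ vertices contains a cycle of length at most $\sqrt{8q}$ which has at most $2q/3$
vertices strictly on each side.
\end{proposition}

\begin{lemma}\label{lemma:degree}
A triangulated $3$-manifold $\Delta$ with $N$ facets is PL homeomorphic to one with at most $660N$ vertices, all of degree
at most $4000$.
\end{lemma}

\begin{proof}
Suppose that a vertex $v$ has degree $q>4000$. Let $Z$ be a cycle in $\lk(v)$ as in Proposition \ref{prop:miller}, and
let $B_1,B_2$ be the two discs which it bounds. Replace $\st(v)$ by the ball
\begin{align}
(v_1\ast B_1)\cup(v_2\ast B_2)\cup(\overline{\{v_1,v_2\}}\ast Z), \nonumber
\end{align}
where $v_1,v_2$ are new vertices. The number $f_1$ of edges grows by $f_0(Z)+1\leq3\sqrt q$. The degrees of $v_1$ and $v_2$
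are at least $q/3$ and have sum at least $q$, and no other degree decreases. So the sum $\Psi$ of the square roots of all
degrees grows by at least $(\sqrt{1/3}+\sqrt{2/3}-1)\sqrt q\geq\sqrt q/3$. Thus $f_1-9\Psi$ does not increase.

We have $\sqrt x\leq x/36+9$ for all $x\geq0$, and $\sqrt x\leq x/36$ for $x\geq36^2$. All new vertices have degree greater
than $36^2$. So after any number of such operations we have $\Psi\leq f_1/18+9f_0(\Delta)$, and hence
\begin{align}
f_1\leq f_1(\Delta)+9\Psi\leq f_1(\Delta)+f_1/2+81f_0(\Delta). \nonumber
\end{align}
Since $f_1(\Delta)\leq6N$ and $f_0(\Delta)\leq4N$, this gives $f_0\leq f_1\leq660N$. Each operation increases $f_1$, so the
process stops.
\end{proof}

Call a triangulation $\Delta$ of a $3$-manifold $M$ {\em $g_2$-minimal} if $g_2(\Delta)=\Gamma(M)$. The following facts are
due to Walkup \cite{Wa}. See \cite[Sections 1, 3 and 4]{LSS} for this formulation.

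\begin{proposition}[Walkup]\label{prop:walkup}
We have $\Gamma(S^3)=0$, and $\Gamma(M)>0$ for all other $3$-manifolds. Both $S^2$-bundles over $S^1$ have triangulations
with at most $30$ facets. If $\Delta$ is $g_2$-minimal and is not the boundary of the $4$-simplex, then one of the
following holds.
\begin{enumerate}[{\rm (i)}]
\item $f_1(\Delta)>\frac92f_0(\Delta)$.
\item $\Delta$ is a connected sum, along a facet, of $g_2$-minimal triangulations $\Delta'$ and $\Delta''$, and
$g_2(\Delta)=g_2(\Delta')+g_2(\Delta'')$.
\item $\Delta$ arises from a $g_2$-minimal triangulation $\Delta'$ by a handle addition, and $g_2(\Delta)=g_2(\Delta')+10$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lemma:gamma}
Every $3$-manifold $M\neq S^3$ has a triangulation with at most $7\Gamma(M)$ facets.
\end{lemma}

\begin{proof}
We argue by induction on $\Gamma(M)$. Among the $g_2$-minimal triangulations of $M$, let $\Delta$ have the fewest vertices.
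In case (i) we have $f_0<2g_2$, so $f_3=f_1-f_0=g_2+3f_0-10\leq7g_2$. In case (ii) neither summand is a sphere, by the
choice of $\Delta$. So the induction hypothesis applies to both, and we take the connected sum of the triangulations
which it provides. In case (iii), $M$ is an $S^2$-bundle over $S^1$, or the connected sum of such a bundle with a manifold
$M'\neq S^3$ such that $\Gamma(M')=\Gamma(M)-10$. So $7(\Gamma(M)-10)+30$ facets suffice.
\end{proof}

Let $t(M)$ be the least number of tetrahedra from which $M$ can be obtained by gluing their faces in pairs. The result
of the gluing is not required to be a simplicial complex.

\begin{theorem}\label{theo:three}
There is an absolute constant $C$ such that every connected closed $3$-manifold $M\neq S^3$ satisfies
\begin{align}
\sqrt{2\,\Gamma(M)}\leq n(M)\leq C\sqrt{\Gamma(M)}\qquad\mbox{and}\qquad\sqrt{2\,t(M)}\leq n(M)\leq C\sqrt{t(M)}. \nonumber
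\end{align}
\end{theorem}

\begin{proof}
The lower bounds follow from \eqref{heawood} and from $f_3=f_1-f_0\leq f_0^2/2$. By Lemma \ref{lemma:degree} and Theorem
\ref{theo:main}, we have $n(M)=O(\sqrt N)$ whenever $M$ has a triangulation with at most $N$ facets. Lemma
\ref{lemma:gamma} allows us to take $N=7\Gamma(M)$. We can also take $N=576\,t(M)$, since the second barycentric
subdivision of a gluing of tetrahedra is a simplicial complex.
\end{proof}

Lackenby and Purcell \cite{LP} proved that $t(L(p,q))$ is, up to absolute constant factors, the sum of the terms of the
continued fraction of $p/q$. This gives the vertex numbers of lens spaces.

\begin{corollary}\label{cor:lens}
Let $0<q<p$ be coprime, and let $[a_0,\dots,a_r]$ be the continued fraction of $p/q$ with positive terms. Then
$n(L(p,q))=\Theta(\sqrt{a_0+\dots+a_r})$.
\end{corollary}

\begin{corollary}\label{cor:count}
The number of homeomorphism types of $3$-manifolds $M$ with $n(M)\leq n$ is $n^{\Theta(n^2)}$.
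\end{corollary}

\begin{proof}
A triangulation on at most $n$ vertices has fewer than $n^2$ facets, chosen from fewer than $n^4$ sets. This gives the
upper bound. For the lower bound, take a connected simple cubic graph on $2k$ vertices. Put a copy of the product of a
pair of pants with a circle at each vertex, and glue boundary tori along the edges by maps which exchange the two circle
factors. The resulting manifold has $t(M)=O(k)$, and the graph can be recovered from its JSJ decomposition. There are
$k^{\Omega(k)}$ such graphs, and by Theorem \ref{theo:three} we can take $k$ of order $n^2$.
\end{proof}

For hyperbolic manifolds we use two geometric results, from \cite{Br} and \cite{BE} respectively.

\begin{proposition}[Breslin]\label{prop:breslin}
For all $d$ and $\varepsilon>0$ there is a constant $K$ such that each closed hyperbolic $d$-manifold with injectivity
radius at least $\varepsilon$ has a geodesic triangulation whose $d$-simplices are $K$-bilipschitz to the standard
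Euclidean simplex.
\end{proposition}

\begin{proposition}[Benjamini--Eldan]\label{prop:hull}
For every $d$ there is a constant $K_d$ such that the convex hull of any $q$ points of $\HH^d$ has volume at most $K_d\,q$.
\end{proposition}

\begin{theorem}\label{theo:hyp}
For all $d\geq3$ and $\varepsilon>0$ there are constants $c,C>0$ such that every connected closed hyperbolic $d$-manifold
$M$ with injectivity radius at least $\varepsilon$ satisfies
\begin{align}
c\sqrt{\vol(M)}\leq n(M)\leq C\sqrt{\vol(M)}. \nonumber
\end{align}
The constant $c$ does not depend on $\varepsilon$.
\end{theorem}

\begin{proof}
The simplices in Proposition \ref{prop:breslin} have volume bounded below and diameter bounded above. So there are
$O(\vol(M))$ of them, and only boundedly many meet at a vertex. The second barycentric subdivision is a combinatorial
manifold with $O(\vol(M))$ vertices of bounded degree, and Theorem \ref{theo:main} gives the upper bound.

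Now let $\Delta$ be any triangulation of $M$, with $n$ vertices, and lift it to $\HH^d$. Order the vertices of $\Delta$, and
straighten each lifted simplex by geodesic coning in this order. This defines an equivariant map $\HH^d\to\HH^d$ which
sends each simplex into the convex hull of its vertices. The induced map $M\to M$ is homotopic to the identity, so it
is surjective. For each vertex $v$ of $\Delta$ choose a lift, and let $Q_v$ be the convex hull of this lift and its
neighbors. Then the projections of the sets $Q_v$ cover $M$. Each $Q_v$ is the convex hull of at most $n$ points, so
Proposition \ref{prop:hull} gives $\vol(M)\leq K_d\,n^2$.
\end{proof}

\begin{remark}
The volume of a hyperbolic $4$-manifold is proportional to its Euler characteristic. So these manifolds need at least
a constant times $\chi^{1/2}$ vertices, whereas K\"uhnel's inequality $\binom{n-4}{3}\geq10(\chi-2)$ for general
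$4$-manifolds \cite{Ku} gives only the order $\chi^{1/3}$.
\end{remark}

\begin{remark}
The proof of Lemma \ref{lemma:degree} uses the planarity of vertex links. For $d\geq4$, we do not know whether every
combinatorial $d$-manifold with $N$ facets and unrestricted degrees is PL homeomorphic to one with $O(\sqrt N)$ vertices.
\end{remark}

\end{document}
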